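\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\FF{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cY{\mathcal Y}
\newcommand\fm{\mathfrak m}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ta}{Ta}
\DeclareMathOperator{\val}{val}
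\DeclareMathOperator{\dv}{div}

\title{Infinitely many primes of isotypic reduction for unobstructed abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Elkies, an elliptic curve over a number field of odd degree has infinitely many supersingular primes. We prove an analogue for an abelian surface $A$ over such a field, with any polarization and any endomorphism ring: modulo infinitely many primes, $A$ is geometrically isogenous to the square of an elliptic curve. Our only hypothesis excludes one type of supersingular place, with Weil polynomial $(x^2-r)^2$ for a non-square $r$. When $A$ has no extra endomorphisms, it follows that its Kummer surface, of Picard number $17$, has infinitely many jump primes in the sense of Costa and Tschinkel.

The proof applies Hilbert reciprocity to modular functions whose divisors are Humbert surfaces. At a real place, the Hilbert symbol counts walls on one side of an irrational period. At the finite places, we show that a suitable Hecke operator leaves only terms which cannot detect an irrational number.

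MSC20 classifications: primary 11G10, 11G18; secondary 11S15, 14G35, 14J28.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Infinitely many primes of isotypic reduction}

Elkies proved that an elliptic curve has infinitely many supersingular primes if it is defined over a number field of odd degree \cite{El87} or, more generally, over a number field with a real place \cite{El89}. Jao \cite{Jao}, Baba--Granath \cite{BG}, Li--Mantovan--Pries--Tang \cite{LMPT} and Chen \cite{Chen} obtained analogues for points on other Shimura varieties of dimension one.

An abelian surface $A$ with $\End(A_{\overline\QQ})=\ZZ$ is not expected to have infinitely many supersingular primes. The natural substitute is \emph{isotypic reduction}, meaning that the reduction is geometrically isogenous to the square of an elliptic curve. The geometric Picard number of the reduction is at least $4$ at such a prime, and it is $2$ at every other good prime. So these primes form the set $\Pi_{\rm jump}$ of Costa and Tschinkel \cite{CT} for the Kummer surface of $A$. Computations of Elsenhans and Jahnel \cite{EJ} suggest that $p$ belongs to this set with probability of order $p^{-1/2}$, as for supersingular primes of elliptic curves. Whether the set is always infinite is an open problem.

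In this paper, we prove that it is infinite unless $A$ has a place of the following type.

\begin{definition}\label{Dobs}
Let $A$ be an abelian surface over a number field $K$. A place $v\mid p$ is \emph{obstructed} if both of these conditions hold:
\begin{enumerate}
\item over some finite extension of $K_v$, whose residue field has non-square order $r$, the surface $A$ has good reduction with Weil polynomial $(x^2-r)^2$;
\item the Tate module $\Ta_pA$ has a non-zero endomorphism of square zero which commutes with an open subgroup of the inertia group at $v$.
\end{enumerate}
We call $A$ \emph{unobstructed} if it has no obstructed place.
\end{definition}

We state the result here for fields of odd degree. It is deduced from Theorem~\ref{Tmain}, which also allows fields of even degree.

\begin{theorem}\label{Tintro}
Let $A$ be an unobstructed abelian surface over a number field of odd degree. Then there are infinitely many primes at which $A$ has isotypic reduction and some power of Frobenius has trace zero.
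\end{theorem}

Apart from Definition~\ref{Dobs}, nothing is assumed about the polarization, the Galois image, the bad reduction, the primes above $2$, or the supersingular places. For $A=E^2$, which is always unobstructed, we recover \cite{El87}. For any $A$ as in the theorem, the Kummer surface has geometric Picard number at least $20$ modulo infinitely many primes.

\begin{corollary}\label{Ctors}
Let $A$ be a principally polarized abelian surface over a number field $K$ of odd degree. Suppose that $A(K)$ contains $(\ZZ/3)^2$, and that $A$ is not potentially supersingular at any place above $3$. Then the conclusion of Theorem~\ref{Tintro} holds.
\end{corollary}

Genus two Jacobians with this torsion form a three-parameter family \cite{BFT}.

We do not solve the problem for every abelian surface. We expect that Theorem~\ref{Tintro} holds in the presence of obstructed places, but our proof fails there (Remark~\ref{Robs}). Without a constraint on the Galois image, such as the one in Corollary~\ref{Ctors}, we also know no finite test for being unobstructed.

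\subsection{An approach using Humbert surfaces}

In place of CM points, we use Humbert surfaces. These parametrize abelian surfaces with a self-adjoint endomorphism $s$ of trace zero such that $s^2=m$. The Humbert surface determines $s$ only up to sign. If a reduction of $A$ lies on it and Frobenius sends $s$ to $-s$, then that reduction is isotypic. We record this sign by a level structure, which turns it into a quadratic Galois character $\chi$.

\subsection{Review of the argument of Elkies}

The proof in \cite{El87} can be read as the product formula for the Hilbert symbols $(-\ell,f(j_E))_v$. Here $\ell$ is an auxiliary prime and $f$ is a product of two class polynomials. Suppose $E$ has finitely many supersingular primes. Then:
\begin{itemize}
\item[(i)] the symbol is trivial at the ordinary primes other than $\ell$;
\item[(ii)] it is trivial at the bad and supersingular primes, because $\ell$ is chosen so that they split in $\QQ(\sqrt{-\ell})$, and at $\ell$, because $f$ is a square modulo $\ell$;
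\item[(iii)] it is non-trivial at the real place, because of the location of the real roots of $f$.
\end{itemize}

\subsection{Strategy of the proof}

We consider the symbols $(\chi,f(A))_v$ for modular functions $f$ whose divisors are sums of Humbert surfaces. The analogue of (i) is Lemma~\ref{Lgood}. For (iii), the real locus of the moduli space is cut by walls at rational values of a period $\delta$. Up to an error term, the real symbol counts the walls beyond $A$ (Proposition~\ref{Preal}).

Step (ii) has no direct analogue, because $\chi$ is imposed by $A$ and cannot be made to split. Instead, we show that the symbols at the Hecke translates of $A$, viewed as functions of $f$, span a finite-dimensional space up to explicit terms. A polynomial in a Hecke operator then removes the finite-dimensional part. There are three cases at a place above $p$.
\begin{itemize}
\item If $A$ is neither supersingular nor totally degenerate, we use $p$-power isogenies and Sen's theorem on ramification groups (Section~\ref{Smixed}).
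\item If $A$ is supersingular, we use the compactness of a prime-to-$p$ Hecke orbit (Section~\ref{Sss}). Definition~\ref{Dobs} is needed only here.
\item If $A$ is totally degenerate, a product expansion leaves a second count of walls (Section~\ref{Storic}).
\end{itemize}

Finally, we take $m=n\ell_1\ell_2$ and vary the ratio of the primes $\ell_1,\ell_2$. The real terms jump at irrational values of the ratio, and the surviving finite terms do not. This contradicts the product formula.

\subsection{Related work}

\begin{remark}
Using Arakelov theory, Charles \cite{Cha} proved that two elliptic curves over a number field become geometrically isogenous modulo infinitely many primes. Shankar and Tang \cite{ShT} proved that a surface with real multiplication has infinitely many non-simple reductions, and \cite{SSTT,Tay} extend this to all abelian surfaces. A non-simple reduction of a generic surface may have Picard number $2$, so these results do not produce isotypic reductions for it.
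\end{remark}

\begin{remark}
In \cite{LMPT}, real signs on a Shimura curve are controlled by choosing primes subject to both congruence and archimedean conditions. Our last step is a version of this technique. Chen \cite{Chen}, following a suggestion of Lam, makes divisors on a Shimura curve principal by applying a Hecke polynomial, and studies its effect on real points modulo $2$. We use the same device in Lemma~\ref{Lprincipal}. The description of Humbert surfaces by special endomorphisms is that of \cite{KR}. The products in Section~\ref{Storic} are modelled on those of Borcherds \cite{Bor}.
\end{remark}

\tableofcontents

\section{Special endomorphisms and Humbert surfaces}

In this section, we fix the auxiliary data and construct the modular functions. The main outputs are the Hecke relation in Lemma~\ref{Lhecke} and the principal divisors in Lemma~\ref{Lprincipal}. Until Section~\ref{Spol}, all abelian surfaces are principally polarized.

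\subsection{Special endomorphisms}

For a unimodular symplectic lattice $\Lambda$ of rank $4$, let $L(\Lambda)$ be the group of self-adjoint endomorphisms of trace zero. It has rank $5$ and generates the algebra $\End(\Lambda_\QQ)$. For $s\in L(\Lambda)$, the square $s^2$ is an integer. The resulting quadratic form has signature $(3,2)$ and is unimodular over $\ZZ[1/2]$. Similitudes act on $L(\Lambda)_\QQ$ by conjugation, with determinant $1$. We use the same notation for symplectic modules over $\ZZ/q$ with $q$ odd.

For an abelian surface $B$, let $L(B)$ be the lattice of geometric endomorphisms which have trace zero and are fixed by the Rosati involution. It is positive definite, and its rank is one less than the geometric Picard number. If $B$ has potentially good reduction in characteristic $p$, we write $\bar B$ for the reduction over $\overline\FF_p$. Then $L(B)$ injects into $L(\bar B)$, and the cokernel has no torsion prime to $p$.

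If a quadratic lattice is anisotropic over $\QQ_\ell$, then $\val_\ell(s^2)$ is bounded on the vectors $s$ not divisible by $\ell$. A definite lattice of rank at most $3$ is anisotropic at some prime, and at infinitely many if the rank is at most $2$.

\begin{lemma}\label{Laniso}
If $B/\overline\FF_p$ is not supersingular, then $L(B)$ is anisotropic at some prime $\ell\neq p$.
\end{lemma}

\begin{proof}
The rank is $1$ unless $B$ is isogenous to $E^2$ with $E$ ordinary, in which case it is $3$. In that case, $L(B)_\QQ$ contains a multiple of the norm form of $\End^0(E)$, a field in which $p$ splits. So $L(B)$ is isotropic at $p$, and hence anisotropic at another prime.
\end{proof}

\subsection{Exceptional places}

A place of good reduction of $A/K$ is \emph{exceptional} if conjugation by the Frobenius endomorphism $\pi$ has even order on $L(\bar A)$.

\begin{lemma}\label{Lexc}
\begin{enumerate}
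\item At an exceptional place, the reduction is isotypic and a power of $\pi$ has trace zero.
\item If a complex conjugation acts non-trivially on $L(A)$, then there are infinitely many exceptional places.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A power of $\pi$ anticommutes with a non-zero $s\in L(\bar A)$. As $s$ is an isogeny, that power has trace zero. If $\bar A$ is not isotypic, then either it is simple and $\End^0(\bar A)$ is a field, or it is isogenous to a product of two non-isogenous elliptic curves. In both cases, all self-adjoint endomorphisms are central, which is a contradiction.

(2) This follows from the Chebotarev density theorem and the injectivity of $L(A)\to L(\bar A)$.
\end{proof}

The following assumption is in force until the end of Section~\ref{Storic}.

\begin{assumption}\label{Afinite}
The number field $K$ has a real place, and $A/K$ is unobstructed and has finitely many exceptional places.
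\end{assumption}

By Lemma~\ref{Lexc}(2), complex conjugation fixes $L(A)$. Its fixed space in $L(H_1(A(\CC),\ZZ))$ has signature $(2,1)$; see Section~\ref{Swalls}. So $L(A)$ has rank at most $2$.

\begin{notation}\label{Ndata}
We make the following choices, in order.
\begin{enumerate}
\item $N$ is a squarefree multiple of $6$ which is divisible by the residue characteristics of all bad and all exceptional places.
\item $\ell_0\equiv-1\bmod 12$ is a prime such that $\val_{\ell_0}(s^2)$ is even for all non-zero $s\in L(A)$. Any prime congruent to $-1$ modulo $24\operatorname{disc}L(A)$ will do.
\item $P$ is a squarefree integer, divisible by $N$, by $\ell_0$, and by the following primes for each $v\mid N$ of potentially good reduction. If $\bar A$ is not supersingular, we take a prime as in Lemma~\ref{Laniso}. If it is supersingular, then $G_{K_v}$ acts on $L(\bar A)$ through a finite group. For each element whose $(-1)$-eigenspace has rank at most $3$, we take a prime at which that eigenspace is anisotropic.
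\item $q=q_1q_2$, where $q_1\neq q_2$ are primes congruent to $-1$ modulo $8P$. So every prime dividing $P$ is a square modulo $q_i$, and $-1$ is not.
\end{enumerate}
For $k\geq2$, let $\cM_k$ be the set of positive multiples $m$ of $P^k$ which are prime to $q$ and have $\val_{\ell_0}(m)$ odd.
\end{notation}

\subsection{Marked Humbert surfaces}

A \emph{marking} of $B$ is an element of $L(B[q])$ which is non-zero modulo $q_1$ and modulo $q_2$, taken up to multiplication by squares in $(\ZZ/q)^\times$. A marking $\eta$ is never equal to $-\eta$. Every $s\in L(B)$ with $s^2$ prime to $q$ defines a marking.

Let $\cA$ be the moduli stack of principally polarized abelian surfaces. Let $Y\to\cA_\QQ$ be the finite \'etale cover which classifies pairs $(B,\pm\eta)$, and let $\cY$ be the normalization of $\cA_{\ZZ[1/N]}$ in $Y$. For $y\in Y(F)$, the group $G_F$ acts on $\{\eta,-\eta\}$ through a character $\chi_y:G_F\to\{\pm1\}$.

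For $m$ prime to $q$, let $Z(m)$ be the divisor on $Y$ along which there exists $s\in L(B)$ with $s^2=m$ and marking $\eta$. In the complex uniformization, it is the sum of the hypersurfaces $s^\perp$ where $s$ is holomorphic, over all $s\in L(\Lambda)$ with $s^2=m$ and marking $\eta$. For $m\in\cM_2$, define
\begin{equation}\label{EH}
H(m)=\sum_{d\mid P}\mu(d)Z(m/d^2).
\end{equation}
This is the part of $Z(m)$ where $s$ is \emph{$P$-primitive}, that is, not divisible by any prime factor of $P$. The divisors $H(m)$ are linearly independent, because a primitive vector of norm $m$ contributes to no $H(m')$ with $m'<m$. We use the same notation for their closures in $\cY$.

\begin{definition}
Let $\cF_k$ be the group of invertible rational functions $f$ on $Y$ whose divisor on $\cY$ has the form $\sum_{m\in\cM_k}c_f(m)H(m)$.
\end{definition}

By the choice of $\ell_0$, these functions have no zero or pole at any surface isogenous to $A$.

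\subsection{Hecke operators}

For $p\mid N$, let $T_p$ be the correspondence which sends $(B,\pm\eta)$ to the sum of its quotients by the Lagrangian subgroups of $B[p]$, with the transported marking. These correspondences commute, and they extend to finite \'etale correspondences on $\cY$. They act on rational functions by taking norms, and $\dv(T_pf)=T_p\dv(f)$.

\begin{lemma}\label{Lhecke}
If $p\mid N$ and $m\in\cM_4$, then
\[T_pH(m)=H(p^2m)+(p^2+p)H(m)+p^3H(m/p^2).\]
\end{lemma}

\begin{proof}
By \eqref{EH}, it suffices to prove the formula for $Z(m)$ when $p^2\mid m$. Multiplication by $p$ preserves markings. So, for $s\in L(\Lambda)_\QQ$ with $s^2=m$, we must count the Lagrangians $M\subset\Lambda/p$ whose preimage $\Lambda_M\subset\Lambda$ is stable under $s$. There are none unless $ps\in L(\Lambda)$.

If $s\in pL(\Lambda)$, all $1+p+p^2+p^3$ Lagrangians qualify. If $s\in L(\Lambda)\setminus pL(\Lambda)$, then $s\bmod p$ has square zero and the form $\langle sx,x'\rangle$ is alternating. So its image and its kernel are the same Lagrangian $M_0$. Then $M$ is stable if and only if $M\cap M_0\neq0$, which gives $1+p+p^2$ choices. If $ps\in L(\Lambda)\setminus pL(\Lambda)$, the only choice is $\Lambda_M=ps\Lambda+p\Lambda$. These counts agree with the right-hand side.
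\end{proof}

Let $\cH$ be the set of products of monic polynomials, each in a single operator $T_p$ with $p\mid N$. We write $[t]$ for the basis elements of the group ring $\FF_2[\RR_{>0}]$. This ring is a domain, because $\RR_{>0}$ is an ordered group. For $h\in\cH$, let $\hat h=\sum_dh_d[d]$ be the image of $h$ under $T_p\mapsto[p^2]+p[p^{-2}]$. Then $\hat h\neq0$, and for $k$ large,
\begin{equation}\label{Eshift}
hH(m)\equiv\sum_dh_dH(dm)\bmod 2\qquad(m\in\cM_k).
\end{equation}

\begin{lemma}\label{Lprincipal}
There exists $h_0\in\cH$ such that $h_0D$ is principal for every Weil divisor $D$ on $\cY$.
\end{lemma}

\begin{proof}
Adding a full level $q$ structure presents $\cY$ as the quotient stack of a normal scheme $\mathcal W$, of finite type over $\ZZ$, by a finite group $G$. The class group and the unit group of $\mathcal W$ are finitely generated, by theorems of Roquette; see \cite{Kah} and \cite[Ch.~2, \S7]{Lang}. The kernel of $\mathrm{Cl}(\cY)\to\mathrm{Cl}(\mathcal W)$ embeds in $H^1(G,\mathcal O(\mathcal W)^\times)$, which is finite. So $\mathrm{Cl}(\cY)$ is finitely generated, and a monic polynomial in $T_2$ kills it.
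\end{proof}

\section{A reciprocity law}

In this section, we define a local term at each place of $K$ and show that it vanishes at the finite places not dividing $N$. We then give the criterion, Lemma~\ref{Lcrit}, which is used at the remaining places.

\subsection{The local terms}

Let $F$ be a local field and $\chi:G_F\to\{\pm1\}$ a character. For $a\in F^\times$, let $(\chi,a)\in\FF_2$ be $0$ exactly when $a$ is a norm from the field cut out by $\chi$. For $y\in Y(F)$, put $e_y(f)=(\chi_y,f(y))$. Define
\[\Theta_v(f)=\sum_ye_y(f),\]
where $y$ runs over the closed points of the fiber of $Y$ above $A_{K_v}$. Hilbert reciprocity, applied to the residue fields of the fiber above $A$, gives
\begin{equation}\label{Erecip}
\sum_v\Theta_v(f)=0\qquad(f\in\cF_2).
\end{equation}
Complex places contribute zero.

The projection formula states that $(\chi,N_{F'/F}a)=(\chi|_{G_{F'}},a)$. It shows that $\Theta_v(T_\ell^jf)$ is a sum of terms $e_y(f)$. Here $y=(A/C,\pm\eta)\in Y(F')$, with $C\subset A[\ell^\infty]$ defined over a finite extension $F'\subset K_v(A[q\ell^\infty])$ of $K_v$. We call such points \emph{$\ell$-translates}.

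\begin{lemma}\label{Lgood}
If $v$ is finite and $v\nmid N$, then $\Theta_v=0$ on $\cF_2$.
\end{lemma}

\begin{proof}
Choose $i$ with $v\nmid q_i$. Define $Y_i$ like $Y$, but with markings modulo $q_i$. It extends to a finite \'etale cover of $\cA_{\ZZ[1/Nq_i]}$. The characters $\chi_y$ are pulled back from $Y_i$. Hence $\Theta_v(f)=\sum_y(\chi_y,f_i(y))$, where $f_i$ is the norm of $f$ to $Y_i$, and $y$ now runs over the fiber of $Y_i$.

Each $\chi_y$ is unramified. If a term is non-zero, then $\chi_y\neq1$ and $f_i(y)$ is not a unit. The second condition puts the reduction of $y=(A,\pm\eta)$ in the closure of the image of some $Z(m)$. So some $s\in L(\bar A)$ has marking $\eta$. By the first condition, a power of Frobenius sends $\eta$ to $-\eta$. Thus Frobenius has even order on $L(\bar A)$, and $v\mid N$.
\end{proof}

\subsection{Negligible terms}

For $\theta:\cM_k\to\FF_2$ and $f\in\cF_k$, write $\langle\theta,f\rangle=\sum_mc_f(m)\theta(m)$. For $t>0$, the notation $(\ell_1,\ell_2)\to t$ means that the primes $\ell_1,\ell_2$ tend to $1$ in $\widehat\ZZ$, while $\ell_1/\ell_2$ tends to $t$ in $\RR$. Such sequences exist for every $t$, by the prime number theorem in arithmetic progressions.

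\begin{definition}
A function $\theta:\cM_k\to\FF_2$ is \emph{regular} if $\theta(n\ell_1\ell_2)$ has a limit as $(\ell_1,\ell_2)\to t$, for every irrational $t>0$ and every $n\in\cM_k$ dividing a power of $P$. We then also call $\langle\theta,\cdot\rangle$ regular.

A homomorphism $\Theta:\cF_{k_0}\to\FF_2$ is \emph{negligible} if $f\mapsto\Theta(hf)$ is regular on $\cF_k$, for some $h\in\cH$ and all large $k$.
\end{definition}

By \eqref{Eshift}, composition with an element of $\cH$ preserves regularity, after increasing $k$. Since the Hecke operators commute, a finite sum of negligible homomorphisms is negligible.

\begin{lemma}\label{Lcrit}
Let $\Theta$ be a homomorphism defined on the Hecke module generated by $\cF_2$. Suppose that, for some $\ell\mid N$ and some $k$, the maps $f\mapsto\Theta(T_\ell^jf)$ on $\cF_k$, for $j\geq0$, span a finite-dimensional space modulo regular maps. Then $\Theta$ is negligible.
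\end{lemma}

\begin{proof}
The space is finite, so $\Theta\circ(T_\ell^j-T_\ell^{j'})$ is regular for some $j>j'$.
\end{proof}

To apply this to $\Theta_v$, it suffices to check the same condition for the maps $e_y$, as $y$ runs over the $\ell$-translates.

\section{The real places}

In this section, we attach a period $\delta_w$ to each real place $w$ and compute $\Theta_w$ up to a negligible term.

\subsection{Walls in the real locus}\label{Swalls}

Let $\Lambda=H_1(A_w(\CC),\ZZ)$. Complex conjugation acts on $\Lambda$ by an anti-symplectic involution $c$, whose eigenspaces $\Lambda_\QQ^\pm$ are Lagrangian. Let $L^-\subset L(\Lambda)$ be the sublattice of elements which anticommute with $c$. Such an element amounts to an alternating form on $\Lambda_\QQ^+$ together with one on $\Lambda_\QQ^-$. So $L^-_\QQ$ is a hyperbolic plane. Choose primitive $u_1,u_2\in L^-$, killing $\Lambda_\QQ^-$ and $\Lambda_\QQ^+$ respectively, with signs such that
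\[(au_1+bu_2)^2=\kappa_wab,\qquad\kappa_w>0.\]
The integer $\kappa_w$ is a power of $2$, because $L^-$ is unimodular over $\ZZ[1/2]$.

If $au_1+bu_2\in L^-$, then $a,b\in\kappa_w^{-1}\ZZ$. If moreover its norm is divisible by $\kappa_w$, then one of $a,b$ is an integer, and hence so is the other. So, for $m\in\cM_k$ with $k$ large, the $P$-primitive vectors of norm $m$ in $L^-$, up to sign, correspond to the set
\[S_w(m)=\{(a,b)\in\ZZ_{>0}^2:\kappa_wab=m,\ \gcd(a,b,P)=1\}.\]

The polarized complex structures $J$ on $\Lambda_\RR$ which anticommute with $c$ correspond to the positive definite forms $R=\langle\cdot,J\cdot\rangle$ on $\Lambda_\RR^+$. Let $\mathcal R$ be the cone of these forms. It parametrizes the real abelian surfaces with homology $(\Lambda,c)$. If $\epsilon$ is an alternating $2\times2$ matrix, then $R\epsilon R=\det(R)\epsilon$. It follows that $au_1+bu_2$ commutes with $J$ if and only if $a=b\,\delta(R)$, where $\delta$ is a fixed positive multiple of the determinant.

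Let $\delta_w$ be the value of $\delta$ at $A$. The definitions of $\kappa_w$ and $\delta_w$ do not use Assumption~\ref{Afinite}. Under that assumption, $\delta_w$ is irrational by Lemma~\ref{Lexc}(2).

\subsection{The real local term}

Define $\theta_w(m)=\#\{(a,b)\in S_w(m):a/b>\delta_w\}\bmod2$.

\begin{proposition}\label{Preal}
The homomorphism $\Theta_w-\langle\theta_w,\cdot\rangle$ is negligible.
\end{proposition}

\begin{proof}
Modulo $2$, the value $\Theta_w(f)$ is the number of pairs $\pm\eta$ with $c\eta=-\eta$ and $f(A,\pm\eta)<0$. Fix such an $\eta$, and view $f$ as a real meromorphic function on $\mathcal R$.

Suppose $s$ has marking $\eta$ and $s\notin L^-$. Then $csc\neq s$, because the markings differ. So $s$ and $csc$ are independent, and $s^\perp\cap\mathcal R\subset s^\perp\cap(csc)^\perp$ has real codimension at least $2$. Hence the sign of $f$ changes only across the finitely many walls $\delta=a/b$, according to the parity of its order along them. In particular, the sign is constant on the connected region where $\delta$ is large.

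Each pair $\pm s\in L^-$ of norm prime to $q$ defines exactly one pair $\pm\eta$, and it satisfies $c\eta=-\eta$. Summing over $\eta$ gives $\Theta_w=\langle\theta_w,\cdot\rangle+\Theta^\infty$. Here $\Theta^\infty(f)$ is the local term for the surface $A_t$ obtained by scaling $R$ by $t\gg0$.

On $\cF_k$, the map $\Theta^\infty$ depends only on the isomorphism class of $(\Lambda,c)$, and there are finitely many such classes. As $t\to\infty$, each real $2$-translate of $A_t$ has $\delta\to\infty$ in its own cone. The non-real translates contribute zero. So Lemma~\ref{Lcrit} applies to $\Theta^\infty$.
\end{proof}

\section{Places which are neither supersingular nor totally degenerate}\label{Smixed}

In Sections~\ref{Smixed}--\ref{Storic}, we prove that $\Theta_v$ is negligible for every $v\mid N$. This section treats potential toric rank one and potentially good, non-supersingular reduction. We begin with a bound on conductors, which is used again in Section~\ref{Storic}.

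\begin{notation}
Let $p$ be the residue characteristic of $v$. Put $F=K_v$ and $F_1=F(A[q])$, so that $A$ is semistable over $F_1$. For a translate $y\in Y(F')$, put $F''=F'F_1$. Let $X/\ZZ_p$ be the moduli scheme of surfaces $B$ with a similitude $(\ZZ/q)^4\simeq B[q]$. Each marking $\eta$ of $(\ZZ/q)^4$ gives a map $X_{\QQ_p}\to Y$, and $f_\eta$ denotes the pullback of $f$.
\end{notation}

\subsection{A uniform bound on conductors}

\begin{lemma}\label{Lsen}
There is an integer $n_0$ such that $(\chi_y,a)=0$ for every $p$-translate $y\in Y(F')$ and every $a\in F'$ with $a\equiv1\bmod\fm_{F''}^{n_0}$.
\end{lemma}

\begin{proof}
The group $G=\Gal(F(A[qp^\infty])/F)$ is a $p$-adic Lie group. By Sen's theorem \cite{Sen}, each upper ramification group $G^t$ is open in the inertia group $G^0$. Fix $t$ such that $G^t$ acts trivially on $F_1$. If $H\subset G$ is the subgroup fixing $F'$, then $H\cap G^t=H^{\psi(t)}$, where
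\[\psi(t)=\int_0^t[G^0:H^0G^u]\,du\leq t\,[G^0:G^t].\]
The character $\chi_y$ factors through $\Gal(F''/F')$, so it is trivial on $H^{\psi(t)}$. Its conductor is therefore bounded independently of $y$. We conclude because $[F'':F']\leq[F_1:F]$.
\end{proof}

\subsection{Isogenies compatible with an automorphism}

\begin{lemma}\label{Lfinite}
Let $B/\overline\FF_p$ be non-supersingular, and let $\gamma\neq\pm1$ be an automorphism preserving the polarization. Then the $\gamma$-stable finite subgroup schemes of $B[p^\infty]$ are all defined over one finite field.
\end{lemma}

\begin{proof}
Choose a model of $(B,\gamma)$ over a finite field, with Frobenius $\pi$. A finite subgroup scheme is the product of its \'etale, multiplicative and local-local parts. The local-local part of $B[p^\infty]$ has dimension at most one, so its finite subgroup schemes are Frobenius kernels. The multiplicative part is dual to the \'etale part. So it suffices to show that a power of $\pi$ acts on the \'etale Tate module $V$ through $\ZZ_p[\gamma]$.

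This is clear if $V$ has rank one. Suppose it has rank two. If $\gamma$ is not a scalar on $V$, then $\ZZ_p[\gamma]$ has finite index in the commutant of $\gamma$ in $\End(V)$. As $\pi$ is a unit of the commutant, the claim follows.

If $\gamma$ is a scalar $\zeta$ on $V$, then it acts by $\zeta^{-1}$ on the multiplicative part. So $\zeta$ is imaginary quadratic, and $\QQ(\gamma)$ acts by scalars on the Lie algebra of the canonical lift. That lift is therefore geometrically isogenous to the square of a CM elliptic curve. Hence $B$ is isotypic, and a power of $\pi$ is a scalar on $V$.
\end{proof}

\subsection{The local term}

\begin{proposition}\label{Pmixed}
Suppose that $A_{F_1}$ has toric rank one, or good non-supersingular reduction. Then $\Theta_v$ is negligible.
\end{proposition}

\begin{proof}
Let $X^*$ be the minimal compactification of $X$ \cite[Ch.~V]{FC}. It is normal and proper, and its boundary has codimension $2$. Each connected component has an irreducible, generically reduced special fiber. A surface of toric rank one reduces to a boundary point, which is determined up to finitely many choices by the elliptic part of its reduction.

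Lift a $p$-translate $y=(A',\pm\eta)$ to $x\in X(F'')$, and let $\xi\in X^*$ be its reduction. We claim that, for $k$ large and independent of $y$, the point $\xi$ is not in the closure of any $H(m)$ with $m\in\cM_k$. Otherwise, $\xi$ is the reduction of a surface over a $p$-adic field with a $P$-primitive $s$ of norm $m$. In toric rank one, $s$ acts on the character group $\ZZ$, which is impossible because $m$ is not a square. In the case of good reduction, let $\ell\mid P$ be the prime from Lemma~\ref{Laniso}. Then $s$ gives a vector of $L(\bar A')\otimes\ZZ_\ell\simeq L(\bar A)\otimes\ZZ_\ell$ which is not divisible by $\ell$. This bounds $\val_\ell(m)$, and proves the claim.

Let $f\in\cF_k$. On the component of $X^*$ containing $\xi$, write $f_\eta=p^eu$, where $u$ is a unit at the generic point of the special fiber. By the claim and normality, $u\in\mathcal O_{X^*,\xi}^\times$. We have
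\[e_y(f)=e\cdot(\chi_y,p)+(\chi_y,u(x)).\]
As functions of $f$, the first terms lie in a finite-dimensional space. The second term vanishes if $\chi_y$ is unramified. By Lemma~\ref{Lsen}, it always factors through the finite group $(\mathcal O_{X^*,\xi}/\fm_\xi^{n_0})^\times$. By Lemma~\ref{Lcrit}, it remains to show that only finitely many $\xi$ occur with $\chi_y$ ramified.

In toric rank one, this holds because the $p$-power isogeny class of an elliptic curve over $\overline\FF_p$ is finite. In the case of good reduction, the inertia group of $F$ acts on $A[q]$ through a finite group of automorphisms of $\bar A$ \cite{ST}. Take $\sigma$ in the inertia group of $F'$ with $\chi_y(\sigma)=-1$. The corresponding automorphism $\gamma$ moves a marking, so $\gamma\neq\pm1$. The kernel of $\bar A\to\bar A'$ is $\gamma$-stable. By Lemma~\ref{Lfinite}, $\xi$ is defined over a finite field independent of $y$.
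\end{proof}

\section{Supersingular places}\label{Sss}

In this section, $\bar A$ is supersingular. The divisors $H(m)$ can no longer be kept away from the reduction. We show instead that, near a prime-to-$p$ Hecke orbit, their branches occur in conjugate pairs.

\subsection{A compact set of translates}

Fix $\ell\mid N$ with $\ell\neq p$. There is a finite Galois extension $F_2/F$, containing $F_1$, whose absolute Galois group acts on $\Ta_\ell A$ by scalars. All $\ell$-translates which occur in $\Theta_v(T_\ell^jf)$ are then defined over subfields of $F_2$.

Let $X_A/F$ be the twist of $X$ which classifies surfaces $B$ with a similitude $A[q]\simeq B[q]$. An $\ell$-translate is given by a point $x\in X_A(F')$ and a marking $\eta$ of $A$. There are finitely many possibilities for $F'$, for $\eta$, and for the reduction $\xi$ of $x$. Fix one of them. This determines $\chi=\chi_y$, which we may assume to be non-trivial. The closure $\Omega\subset X_A(F')$ of the corresponding set of points $x$ is compact, since it lies in $X(\mathcal O_{F_2})$.

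Let $\bar A_\xi$ be the surface at $\xi$. The group $\Gal(F_2/F')$ acts on $L(\bar A_\xi)$, and an $\ell$-power isogeny identifies $L(\bar A_\xi)_\QQ$ equivariantly with $L(\bar A)_\QQ$.

\begin{lemma}\label{Lavoid}
For each $z\in\Omega$, there are an integer $k$ and a closed polydisc $D\subset X_{A,F'}^{\rm an}$ around $z$, inside the residue disc of $\xi$, with the following property. If $z'\in D(\overline F)$, and $s\in L(A_{z'})$ is $P$-primitive with $P^k\mid s^2$, then no $\sigma\in\Gal(F_2/F')$ sends the reduction $\bar s$ to $-\bar s$.
\end{lemma}

\begin{proof}
Otherwise, there are points $z_k\to z$, a fixed $\sigma$, and $P$-primitive elements $s_k\in L(A_{z_k})$ such that $P^k\mid s_k^2$ and $\sigma\bar s_k=-\bar s_k$. Let $V^-\subset L(\bar A_\xi)_\QQ$ be the $(-1)$-eigenspace of $\sigma$. We show that $v$ is obstructed.

\emph{Step 1: the $p$-divisibility of $\bar s_k$ is bounded.} Let $\mathcal O$ be the ring of integers of the completed maximal unramified extension of $F_2$. By Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz}, there is a $j$ such that $p^j\End(\bar A_\xi)$ lifts to $A_z$ over $\mathcal O/p^2$. For large $k$, the surfaces $A_{z_k}$ and $A_z$ agree modulo $p^2$. If $p^{j+1}$ divides $\bar s_k$, then $p$ divides the reduction of $s_k$ modulo $p^2$. The kernel of reduction modulo $p^2$ on points is torsion-free, so $s_k$ kills $A_{z_k}[p]$. This contradicts primitivity.

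\emph{Step 2: condition (2) of Definition~\ref{Dobs} holds.} By Step 1, a subsequence of the $\bar s_k$ converges to some $s\neq0$ in $V^-\otimes\QQ_p$, and $s^2=0$. For each $n$, the element $\bar s_k$ lifts to $A_z$ over $\mathcal O/p^n$ once $k$ is large. The endomorphisms of $\bar A_\xi[p^\infty]$ which lift form a closed submodule. So $s$ lifts for all $n$, and defines an endomorphism of $A_z[p^\infty]$ over $\mathcal O$.

For each $n$, the $G_{F_2}$-module $A_z[p^n]$ is isomorphic to $A_x[p^n]\simeq A[p^n]$ for all translates $x$ close to $z$, by Krasner's lemma. By compactness, $\Ta_pA_z\simeq\Ta_pA$. So $s$ gives the required endomorphism.

\emph{Step 3: condition (1) holds.} The space $V^-$ is isotropic at $p$ by Step 2. It is isotropic at the other primes dividing $P$, because they do not divide $\bar s_k$. By Notation~\ref{Ndata}(3), it has dimension greater than $3$. As $\sigma$ has determinant $1$, the dimension is $4$.

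Lift $\sigma$ to an element of the Weil group of positive degree. By \cite{ST}, it acts as the Frobenius $\pi\in\End(\bar A)$ for a finite extension of $F$ over which $A$ has good reduction. Let $r$ be the order of the residue field of that extension, and let $e$ span the line of $L(\bar A)_\QQ$ fixed by $\sigma$. Conjugation by $\pi$ and by $e$ agree on $L(\bar A)$, which generates the central simple algebra $\End^0(\bar A)$. So $\pi\in\QQ e$. Thus $\pi$ is self-adjoint with trace zero, and its characteristic polynomial is $(x^2-r)^2$.

If $r$ is a square, then the involution $\pi/\sqrt r$ splits $\bar A$ up to isogeny as $E_1\times E_2$. Then $V^-\simeq\mathrm{Hom}^0(E_1,E_2)$, with a multiple of the degree form. This is anisotropic at $p$, contrary to Step 2. So $r$ is not a square.
\end{proof}

\subsection{The local term}

\begin{proposition}\label{Pss}
If $A$ is potentially supersingular at $v$, then $\Theta_v$ is negligible.
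\end{proposition}

\begin{proof}
Take $z$, $k$ and $D$ as in Lemma~\ref{Lavoid}. Write $\mathcal O(D)=F'\langle t_1,t_2,t_3\rangle$, with $z$ at the origin. Let $F_\chi/F'$ be the quadratic extension cut out by $\chi$. Both $\mathcal O(D)$ and $\mathcal O(D_{F_\chi})$ are factorial.

Let $f\in\cF_k$, and let $g$ be a prime factor of $f_\eta|_D$. Suppose $g$ stays prime over $F_\chi$. Then $\ker\chi$ is transitive on the geometric components of $\{g=0\}$, so some $\sigma$ with $\chi(\sigma)=-1$ preserves a component. This component lies in the locus where some $\bar s\in L(\bar A_\xi)$, with marking $\eta$ and norm in $\cM_k$, lifts to a $P$-primitive endomorphism. It also lies in the locus where $\sigma\bar s$ lifts. In characteristic $0$, two independent special endomorphisms cut out a locus of dimension at most one. So $\sigma\bar s=\pm\bar s$, and the markings force the minus sign. This contradicts Lemma~\ref{Lavoid}.

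So every prime factor is a norm from $\mathcal O(D_{F_\chi})$, up to a unit. Hence $f_\eta|_D$ is the product of a norm, a constant $a\in F'^\times$, and a unit $u$ with $u(0)=1$. The non-constant coefficients of $u$ lie in $\fm_{F'}$, so $u$ takes square values at the $F'$-points with all $|t_i|\leq|4|$. Thus $e_y(f)=(\chi,a)$ for every translate $y$ in this neighborhood of $z$.

The neighborhood does not depend on $f$, and finitely many such neighborhoods cover $\Omega$. So for $k$ large there are only finitely many distinct maps $e_y$ on $\cF_k$. We conclude by Lemma~\ref{Lcrit}.
\end{proof}

\begin{remark}\label{Robs}
At an obstructed place, branches with $\sigma\bar s=-\bar s$ can accumulate on $\Omega$. The local term then involves the parity of a weighted count of vectors in a definite lattice of rank $4$. We cannot show that this count fails to cancel the real terms.
\end{remark}

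\section{Totally degenerate places}\label{Storic}

In this section, $A_{F_1}$ has toric rank two. We factor $f$ on the Mumford uniformization into a monomial, a unit and an infinite product. The first two factors give a finite-dimensional space of maps, and the third gives regular maps.

\subsection{Humbert surfaces near the cusp}

We use the uniformization of totally degenerate abelian varieties, which is functorial and valid in families; see \cite{BL} and \cite[Ch.~III]{FC}. Let $F_0=\QQ_p(\mu_q)$. Let $U$ be the analytic space over $F_0$ of symmetric pairings $z:\ZZ^2\times\ZZ^2\to\mathbb G_m$ such that $\beta=\val z$ is positive definite. Each $\lambda\in\mathrm{Sym}^2\ZZ^2$ defines a monomial $z^\lambda$, of valuation $\langle\lambda,\beta\rangle$. The surface $A_z$ with period pairing $z^q$ has a standard level $q$ structure, so each $f_\eta$ pulls back to $U$.

For $s\in M_2(\ZZ)$ of trace zero, put $\lambda_s=(se_1)e_2-e_1(se_2)$, where $e_1,e_2$ is the standard basis. Then $s$ defines an element of $L(A_z)$ exactly on the locus $z^{q\lambda_s}=1$, and all special endomorphisms arise in this way. The action on $A_z[q]$ is an injective additive function of the pair $(s\bmod q,\,z^{\lambda_s})$. So for fixed $\eta$, the pullback of $Z(m)$ is
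\[\sum_{s\in\Sigma(m)}\dv(1-\zeta_sz^{\lambda_s}).\]
Here $\Sigma(m)$ consists of the $s$ with $s^2=m$ in certain classes modulo $q$, and $\zeta_s\in\mu_q$ depends only on $s\bmod q$.

Let $y=(A',\pm\eta)\in Y(F')$ be a $p$-translate, and put $\chi=\chi_y$. Choose a basis of the character group of $A'$ for which the monodromy pairing is Minkowski reduced. Then $y$ comes from a point $z_0\in U(F'')$, and $\beta=\val_{F''}z_0$ is integral and reduced.

The group $\Gamma=\Gal(F''/F')$ acts on the character group by matrices $\gamma_\sigma$ preserving $\beta$. It acts semilinearly on $U_{F''}$, fixing $z_0$ and sending $z^\lambda$ to a $\mu_q$-multiple of $z^{\gamma_\sigma\lambda}$. This action lifts to the family $A_z$ and multiplies $\eta$ by $\chi$. So it fixes $f_\eta$, and it permutes $\Sigma(m)$ by
\[\sigma*s=\chi(\sigma)\gamma_\sigma s\gamma_\sigma^{-1}.\]

\subsection{A product expansion}

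Since $\beta$ is reduced, its stabilizer fixes one of the three forms $x_1^2+x_2^2$ and $x_1^2\pm x_1x_2+x_2^2$. Call this form $\beta_0$. From now on, $\val_{\ell_0}(m)$ is odd. If $\langle\lambda_s,\beta_0\rangle=0$, then $s$ is an antilinear endomorphism of $\ZZ[i]$ or of $\ZZ[\zeta_3]$, and $s^2$ is a norm from that ring. This is impossible for $s\in\Sigma(m)$, as $\ell_0\equiv-1\bmod12$.

Put $\phi_s=(\zeta_sz^{\lambda_s})^{\pm1}$, where the sign is that of $\langle\lambda_s,\beta_0\rangle$, and define
\[\Psi_m=\prod_{s\in\Sigma(m)}(1-\phi_s).\]
Given a bound $C$ and a compact set of positive forms, only finitely many $s$ of norm $m$ have $\val\phi_s\leq C$ somewhere above that set. Indeed, $\langle\lambda_s,\cdot\rangle$ is then bounded at some point of a segment joining that set to $\beta_0$, and together with $s^2=m$ this bounds $s$. So the product converges on $U$. Its divisor is $Z(m)$, and it is $\Gamma$-invariant because $\sigma\phi_s=\phi_{\sigma*s}$.

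Let $f\in\cF_2$, and write $\dv f=\sum b_mZ(m)$. An invertible function on $U$ has a single dominant monomial. Hence
\begin{equation}\label{Eprod}
f_\eta=az^\rho\cdot u\cdot\prod_m\Psi_m^{b_m},\qquad u=1+\sum_\lambda a_\lambda z^\lambda,
\end{equation}
with $a\in F_0^\times$ and $|a_\lambda z^\lambda|<1$ throughout $U$. The last condition forces $a_\lambda$ to be integral and $\lambda$ to be positive semidefinite. The factors $az^\rho$ and $u$ depend only on $(f,\eta,\beta_0)$, and they are multiplicative in $f$. By uniqueness, they are $\Gamma$-invariant, so their values at $z_0$ lie in $F'$.

\begin{lemma}\label{Lregular}
Let $n$ divide a power of $P$, with $\val_{\ell_0}(n)$ odd, and let $t>0$ be irrational. Then $(\chi,\Psi_{n\ell_1\ell_2}(z_0))$ has a limit as $(\ell_1,\ell_2)\to t$.
\end{lemma}

\begin{proof}
Let $\Gamma_s$ be the stabilizer of $s$, and let $F_s$ be its fixed field. By the projection formula, the orbit of $s$ contributes $(\chi|_{\Gamma_s},1-\phi_s(z_0))$. This vanishes unless some $\gamma=\gamma_\sigma$ anticommutes with $s$. In that case, $\gamma$ has trace zero. If $\gamma^2=-1$, then $s$ is antilinear over $\ZZ[i]$, which was excluded above. So $\gamma$ is a reflection. It is determined by $s$ up to sign, because $\QQ(s)$ is a real quadratic field. In particular, $\Gamma_s$ depends only on $\gamma$.

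The rational matrices which anticommute with $\gamma$ are spanned by two primitive nilpotent matrices $\nu_1,\nu_2$, and $(a\nu_1+b\nu_2)^2$ is $ab$ times a power of $2$. So, once $\ell_1$ and $\ell_2$ are close to $1$ in $\widehat\ZZ$, the elements of $\Sigma(n\ell_1\ell_2)$ which anticommute with $\gamma$ are
\[s=ad\,\nu_1+bd'\nu_2,\qquad a\nu_1+b\nu_2\in\Sigma(n),\qquad dd'=\ell_1\ell_2,\]
with $d,d'$ positive integers. Thus the contributing orbits are indexed by a finite set which does not depend on $(\ell_1,\ell_2)$. We treat one index at a time.

Up to sign, $\lambda_{\nu_i}$ is the square of an eigenvector of $\gamma$. So its pairings with $\beta$ and with $\beta_0$ are non-zero rational numbers, and $z_0^{q\lambda_{\nu_i}}\in F_s$. The ratio $d/d'$ tends to $0$, $\infty$, $t$ or $1/t$. Since $t$ is irrational, each of $\langle\lambda_s,\beta\rangle$ and $\langle\lambda_s,\beta_0\rangle$ tends to $+\infty$ or to $-\infty$. So the same holds for $\val\phi_s(z_0)$.

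If the limit is $+\infty$, then $1-\phi_s(z_0)$ is eventually a square in $F_s$. If it is $-\infty$, then $1-\phi_s(z_0)$ is eventually $-\phi_s(z_0)$ times a square. The square class of $\phi_s(z_0)$ is eventually constant, because $\zeta_s$ is constant and $\lambda_s$ is eventually constant modulo $2q(\ZZ\lambda_{\nu_1}+\ZZ\lambda_{\nu_2})$.
\end{proof}

\subsection{The local term}

\begin{proposition}\label{Ptoric}
If $A_{F_1}$ is totally degenerate, then $\Theta_v$ is negligible.
\end{proposition}

\begin{proof}
There are finitely many pairs $(\eta,\beta_0)$, so we may fix one. By \eqref{Eprod}, $e_y(f)$ is a sum of three terms.

Let $\omega$ be the number of roots of unity in $F_0$. If $az^\rho=g^{2\omega}$ for a monomial $g$ over $F_0$, then each $\sigma g/g$ is a root of unity, so $g^\omega$ is $\Gamma$-invariant. Hence $(\chi,az_0^\rho)$ factors through the group of monomials modulo $2\omega$-th powers. This group is finite and independent of $y$.

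Let $I$ be the identity matrix. As $\beta$ is integral and reduced, $\beta-I/2$ is positive semidefinite. So $u(z_0)\equiv1\bmod\fm_{F''}^{n_0}$ whenever $p^{n_0}$ divides the finitely many $a_\lambda$ with $\langle\lambda,I\rangle\leq2n_0$. This condition defines a subgroup of finite index in $\cF_2$, independent of $y$. By Lemma~\ref{Lsen}, the term $(\chi,u(z_0))$ vanishes on it.

The third term is $\sum_mb_m(\chi,\Psi_m(z_0))$. It is regular, by Lemma~\ref{Lregular} and \eqref{EH}. We conclude by Lemma~\ref{Lcrit}, applied to $T_p$.
\end{proof}

\section{Proof of the main theorem}

We first prove the theorem for principal polarizations, under a condition on the real periods. We then verify that condition in odd degree and pass to arbitrary polarizations.

\begin{notation}
For a principally polarized $A/K$, recall $\kappa_w$ and $\delta_w$ from Section~\ref{Swalls}. Define
\[W(A)=\sum_{w\text{ real}}\big([\delta_w/\kappa_w]+[1/(\delta_w\kappa_w)]\big)\in\FF_2[\RR_{>0}].\]
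\end{notation}

\begin{theorem}\label{Tmain}
Let $A$ be an unobstructed principally polarized abelian surface over a number field $K$. If $W(A)\neq0$, then $A$ has infinitely many exceptional places.
\end{theorem}

\begin{proof}
Suppose not. Then Assumption~\ref{Afinite} holds. Let $\theta=\sum_w\theta_w$. By \eqref{Erecip}, Lemma~\ref{Lgood}, and Propositions~\ref{Preal}, \ref{Pmixed}, \ref{Pss} and~\ref{Ptoric}, the map $\langle\theta,\cdot\rangle$ is negligible. So there are $h\in\cH$ and a regular $\theta'$ such that $\langle\theta,hf\rangle=\langle\theta',f\rangle$ on $\cF_k$, for $k$ large.

By Lemma~\ref{Lprincipal}, we may take $f$ with divisor $h_0H(m)$. Put $g=hh_0$. By \eqref{Eshift}, after increasing $k$, the function
\[m\longmapsto\sum_dg_d\,\theta(dm)\]
is regular on $\cM_k$.

Let $n\in\cM_k$ divide a power of $P$. Each $(a,b)\in S_w(n)$ gives four elements of $S_w(n\ell_1\ell_2)$, according to the positions of $\ell_1$ and $\ell_2$. So for all but finitely many $t$, the limit of $\theta_w(n\ell_1\ell_2)$ as $(\ell_1,\ell_2)\to t$ is
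\[\sum_{(a,b)\in S_w(n)}\big(1+\mathbf 1_{t>\delta_wb/a}+\mathbf 1_{t<a/(b\delta_w)}\big).\]
This is a step function of $t$. Since $S_w(n)$ is symmetric in $a$ and $b$, the formal sum of its jumps is
\[J_w(n)=([\delta_w]+[1/\delta_w])\sum_{(a,b)\in S_w(n)}[a/b].\]
All these jumps occur at irrational numbers. For a regular function, the limit at an irrational $t$ agrees with the limits at nearby points on either side, so there is no jump. Therefore
\begin{equation}\label{Ejump}
\sum_dg_d\sum_wJ_w(dn)=0.
\end{equation}

Take $n=P^e$ with $e$ odd and large. For $(a,b)\in S_w(dn)$, the integers $a$ and $b$ are coprime. The pairs with $b=1$ contribute $[n]\,\hat g\,W(A)$ to \eqref{Ejump}. This is non-zero, because $\FF_2[\RR_{>0}]$ is a domain, and it is supported on fixed multiples of $P^e$. All other pairs have $b\gg2^e$, so their contribution is supported on numbers of size $O(4^{-e}P^e)$. For large $e$, the two contributions cannot cancel. This contradicts \eqref{Ejump}.
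\end{proof}

\subsection{Fields of odd degree and arbitrary polarizations}\label{Spol}

\begin{lemma}\label{Lodd}
Consider an odd number of pairs $(\delta_i,\kappa_i)$ of positive numbers, with $\delta_i$ irrational and $\kappa_i$ rational. Then $\sum_i([\delta_i/\kappa_i]+[1/(\delta_i\kappa_i)])\neq0$.
\end{lemma}

\begin{proof}
Form the graph on $\RR_{>0}$ with one edge joining $\delta_i/\kappa_i$ to $1/(\delta_i\kappa_i)$ for each $i$. If the sum is zero, every vertex has even degree. The edges then split into cycles, one of which has odd length. The product of the two ends of any edge is a rational square. Taking the alternating product around the odd cycle shows that $t^2$ is a rational square for each of its vertices $t$. But every such $t$ is irrational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tintro}]
The property of being unobstructed is preserved by isogenies and by finite extensions of $K$. The conclusion may be checked after either operation.

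Choose a polarization. After an extension of odd degree, the Galois group acts on the $2$-primary part of its kernel through a $2$-group. Dividing $A$ repeatedly by stable subgroups of order $2$, we make the degree of the polarization odd. We then divide the polarization by the largest possible integer, and divide $A$ by stable isotropic subgroups of the kernel. This reduces us to a polarization of type $(1,d)$ with $d$ odd and squarefree.

The subgroups of order $d$ in the kernel are classified by an \'etale $K$-algebra $\prod K_i$. The quotients $A_i/K_i$ are principally polarized and unobstructed. By Lemma~\ref{Lexc}(1), it suffices to find an $A_i$ with infinitely many exceptional places. By Lemma~\ref{Lexc}(2), we may assume that all their periods $\delta$ are irrational.

Let $w$ be a real place of $K$. For each prime $\ell\mid d$, complex conjugation has determinant $-1$ on the $\ell$-part of the kernel, so it preserves exactly two lines. The real places of $\prod K_i$ above $w$ correspond to the choices of one line for each $\ell$. Changing the line at $\ell$ changes the homology lattice only at $\ell$. It does so by $\mathrm{diag}(\ell^{\pm1},1)$ on $\Lambda^+$, and by the inverse on $\Lambda^-$. This multiplies $u_1$ and $u_2$ by $\ell$ and $\ell^{-1}$, in some order. So $\kappa$ is unchanged and $\delta$ is multiplied by $\ell^{\pm2}$.

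Hence there are an irrational $\delta_w$ and a rational $\kappa_w$ such that the places above $w$ have the invariants $(\delta_w\prod_{\ell\mid d}\ell^{\pm1},\kappa_w)$, with each choice of signs occurring once. Therefore
\[\sum_iW(A_i)=\prod_{\ell\mid d}([\ell]+[1/\ell])\cdot\sum_w\big([\delta_w/\kappa_w]+[1/(\delta_w\kappa_w)]\big).\]
A field of odd degree has an odd number of real places, so this is non-zero by Lemma~\ref{Lodd}. Thus Theorem~\ref{Tmain} applies to some $A_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Ctors}]
We check that $A$ is unobstructed. This is clear at the places above $3$. The rational subgroup $M\simeq(\ZZ/3)^2$ is isotropic, because $K$ contains no primitive cube root of unity.

At another place, suppose that a Frobenius $\pi$ has characteristic polynomial $(x^2-r)^2$. Then $\pi^2=r$ and $\pi$ is self-adjoint. As $\pi$ fixes $M$ pointwise, $r\equiv1\bmod3$. So $\pi$ acts on $A[3]$ as a self-adjoint involution with two eigenspaces of dimension $2$. These are orthogonal to each other, and hence non-degenerate. But one of them is $M$, which is a contradiction.
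\end{proof}

\end{document}
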